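\documentclass[10pt]{amsart}

\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}

\newtheorem{stmt}{}[section]
\newenvironment{theorem}{\begin{stmt}{\bf Theorem.}}{\end{stmt}}
\newenvironment{proposition}{\begin{stmt}{\bf Proposition.}}{\end{stmt}}
\newenvironment{lemma}{\begin{stmt}{\bf Lemma.}}{\end{stmt}}
\newenvironment{definition}{\begin{stmt}{\bf Definition.}}{\end{stmt}}
\newenvironment{example}{\begin{stmt}{\bf Example.}\rm}{\end{stmt}}
\newenvironment{remark}{\begin{stmt}{\bf Remark.}\rm}{\end{stmt}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\sH}{\mathcal{H}}
\newcommand{\sK}{\mathcal{K}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}

\title{A Schwarz lemma and rational curves on K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{32J27, 14E30, 32Q15, 32Q20}
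\keywords{Rational curves, K\"ahler manifolds, adjoint classes, Schwarz lemma, extremal discs}

\begin{document}

\begin{abstract}
Cao and H\"oring showed that a compact K\"ahler manifold $X$ whose canonical class is pseudoeffective but not nef contains a $K_X$-negative rational curve, granting a characterisation of uniruledness in lower dimension. We give a short proof that needs neither this characterisation nor the pseudoeffectivity, and that yields the optimal bound on the degree. It rests on a Schwarz lemma in which the curvature hypothesis on the target is replaced by a lower bound for the degrees of rational curves. The lemma follows from the first and second variation at an extremal holomorphic disc.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}

When the canonical bundle of a projective manifold fails to be nef, a theorem of Mori \cite{Mor79, Mor82} says that some rational curve is responsible. H\"oring and Peternell \cite{HP16} treated K\"ahler threefolds, and in arbitrary dimension Cao and H\"oring obtained the following result.

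\begin{theorem} \cite[Thm.1.3]{CH20} \label{theoremCH}
Assume that a compact K\"ahler manifold of dimension less than $n$ is uniruled exactly when its canonical class is not pseudoeffective. Then every compact K\"ahler manifold $X$ of dimension $n$ with $K_X$ pseudoeffective and not nef contains a rational curve $C$ such that $K_X \cdot C<0$.
\end{theorem}

The assumption has since been proved by Ou \cite{Ou25}. We use neither the assumption nor Ou's theorem, and give a direct proof of a stronger statement.

\begin{theorem} \label{theoremmain}
Let $X$ be a compact K\"ahler manifold of dimension $n$ such that $K_X$ is not nef. Then $X$ contains a rational curve $C$ with
$$
0 < -K_X \cdot C \leq n+1.
$$
Given a K\"ahler class $\omega$ such that $\alpha := K_X+\omega$ is nef but not K\"ahler, one can choose $C$ such that $\alpha \cdot C=0$.
\end{theorem}

If $K_X$ is pseudoeffective then $\alpha$ is nef and big, so this also covers the refinement mentioned after \cite[Thm.1.3]{CH20}. The statement of Theorem \ref{theoremmain} is not new: it follows from recent work of Li, Sun, Wang and Zhou \cite[Cor.1.6]{LSWZ26}. Our contribution is the proof. Beyond textbook material it uses four published results: the Aubin--Yau theorem, the removal of singularities for holomorphic curves of finite area, Forstneri\v c's neighbourhood theorem for the graph of a disc, and the factorisation of smooth positive matrix functions on the circle. Each of them is stated where it is needed.

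\subsection{The strategy}

Theorem \ref{theoremmain} reduces in a few lines to the following assertion: if a K\"ahler class $\omega$ has degree greater than $n+1$ on all rational curves, then $K_X+\omega$ is K\"ahler. For this we follow the scheme of Wu--Yau \cite{WY16} and Tosatti--Yang \cite{TY17}. As long as $K_X+t\omega$ is K\"ahler it contains a metric $h$ with $\Ric(h)=t\omega-h$, and a lower bound for $h$ that does not depend on $t$ allows us to decrease $t$ to $1$. In those papers the bound comes from the sign of the holomorphic sectional curvature of $\omega$, through Royden's version of the Schwarz lemma \cite{Roy80}. We show that a numerical hypothesis is enough.

\begin{theorem} \label{theoremschwarz}
Let $X$ be a compact K\"ahler manifold of dimension $n$, and let $\omega$ be a K\"ahler form such that $\omega \cdot C>n+1$ for every rational curve $C \subset X$. Then there is a constant $c>0$, depending only on $(X, \omega)$, such that for every K\"ahler form $h$ on $X$
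$$
\Ric(h) \geq \omega-h \qquad \Longrightarrow \qquad h \geq c\, \omega.
$$
\end{theorem}

\begin{example}
Let $X=\PP^n$, let $\omega_0$ be the Fubini--Study form of degree one on lines, and set $\omega=(n+1)\omega_0$. For every $\varepsilon>0$ the form $h=\varepsilon \omega_0$ satisfies $\Ric(h)=\omega \geq \omega-h$. So the hypothesis cannot be weakened to $\omega \cdot C \geq n+1$.
\end{example}

To prove Theorem \ref{theoremschwarz} we maximise
$$
\exp\big(M |f'(0)|^2_\omega\big) - N \int_\D f^* h
$$
over all holomorphic discs $f: \D \rightarrow X$ of small $h$-area, with no condition on the centre $f(0)$. The constants $M$ and $N$ depend only on $(X,\omega)$. If $h$ is too small in some direction, then a maximiser satisfies $f'(0) \neq 0$. We choose a holomorphic frame $e_1, \ldots, e_n$ of $f^* T_X$ that is $h$-unitary on the boundary, and deform $f$ along the fields $z^k e_j$ for $k=0,1,2$. The second variation first bounds the $\omega$-area of $f$. By Brody's argument and the hypothesis on rational curves, this bounds $|f'(0)|_\omega$ independently of $h$. A second use of the same formulas shows that the convexity of the exponential outweighs the curvature of $\omega$, which contradicts maximality.

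\subsection{Extremal discs and earlier work}

The proof of Theorem \ref{theoremCH} in \cite{CH20} takes place on the null locus of $\alpha$. It combines the theorem of Collins--Tosatti \cite{CT15}, a subadjunction formula, two positivity theorems for relative adjoint classes and the projective minimal model program. Hacon and P\u aun \cite{HP24} extended this approach to generalised pairs. None of these tools appears here, and neither does Mori's theorem.

Our variational technique comes from three recent papers. Du, Guo and Xie \cite{DGX26} construct rational curves on Fano manifolds by deforming discs. The trace formula \eqref{trace} for a boundary-unitary frame is theirs, and so are the vanishing orders $(2,1,\ldots,1)$ that produce the constant $n+1$. The preprint \cite{OAI26} maximises, on a hyperbolic manifold, a functional that involves $|f'(0)|^2$ and an area penalty. It gets boundary regularity by comparing a maximiser with its dilations, as we do, and deduces a lower bound for the volume form $h^n$; see also \cite{Zha26}. The use of Forstneri\v c's theorem to integrate the fields is found in \cite{LSWZ26}. Section \ref{sectiondeformations} is thus a condensed version of known material, included with its proof.

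In these papers the deformations fix the centre of the disc. What appears to be new here is to move the centre as well, and to compensate by the exponential. This bounds the metric $h$ rather than its determinant, and a bound on the metric gives a K\"ahler class at once.

For comparison, \cite{LSWZ26} first proves a pointwise criterion for rational curves. This requires a sequence of minimisation problems, a Green energy term that controls bubbling, and Gromov compactness for stable discs. From the criterion they derive a Miyaoka--Mori inequality for subvarieties, and the subvariety to which it applies is provided by the theorem of Demailly--P\u aun \cite{DP04}. We need none of these steps, and our extremal discs exist by Ascoli's theorem. Their longer route gives more, namely curves through prescribed points and a statement for singular pairs, which we do not address.

\section{Notation and terminology}

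Throughout, $X$ is a connected compact K\"ahler manifold of dimension $n \geq 1$. We use the same letter for a K\"ahler form and its class, and we write $K_X$ for $c_1(K_X)$. A class is nef if it lies in the closure of the K\"ahler cone, so the sum of a nef class and a K\"ahler class is K\"ahler. A rational curve is the image of a non-constant holomorphic map $\PP^1 \rightarrow X$.

We set $dd^c=\frac{i}{2\pi} \partial \bar\partial$. For a K\"ahler form $h=\frac{i}{2\pi} \sum h_{j \bar l}\, dx_j \wedge d\bar x_l$ we put
$$
\langle v,w \rangle_h=\sum h_{j \bar l}\, v_j \bar w_l, \qquad \Ric(h)=-dd^c \log \det (h_{j \bar l}).
$$
Thus $\Ric(h)$ represents $-K_X$.

\begin{definition}
A disc is a holomorphic map $f$ from the open unit disc $\D \subset \C$ to $X$. Its $h$-area is
$$
A_h(f) := \int_\D f^* h = \frac{1}{\pi} \int_\D |f'|_h^2 \, dx\, dy.
$$
A deformation of $f$ is a family of discs $f_t$, for $t \in \C$ near $0$, such that $f_0=f$ and $f_t(z)$ is holomorphic in $(t,z)$.
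\end{definition}

We denote by $m_r(\chi)$ the mean of a function $\chi$ on the circle $|z|=r$. For $\chi$ smooth on $\D$ and $r<1$, Stokes' formula reads
\begin{equation} \label{stokes}
\frac{1}{\pi} \int_{|z|<r} \partial_z \chi \, dx\, dy = m_r(\bar z \chi).
\end{equation}
For a holomorphic function $u$ on $\D$, possibly vector or matrix valued, the means $m_r(|u|^2)$ increase with $r$. If they are bounded, $u$ belongs to the Hardy space $\sH^2$. By Parseval's formula we have $u' \in \sH^2$ if and only if $u$ is continuous on $\overline\D$ with boundary values in the Sobolev space $W^{1,2}(\partial \D)$. The inclusion $W^{1,2}(\partial \D) \subset C^0(\partial \D)$ is compact.

\begin{remark} \label{remarkfinite}
Fix a K\"ahler form $h$ and a number $b>0$. The curves $C$ with $h \cdot C \leq b$ represent only finitely many classes in $H_2(X, \R)$. Indeed, for every smooth closed $2$-form $\eta$ the number $|\int_C \eta|$ is at most a constant times $h \cdot C$, so these classes form a bounded subset of a lattice.
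\end{remark}

\section{Deformations of discs} \label{sectiondeformations}

We recall two results. The first is the case of the projection $\C \times X \rightarrow \C$ in a theorem of Forstneri\v c. The vector bundle occurring in his statement is trivial over a disc.

\begin{theorem} \cite[Thm.1.2]{For07} \label{theoremchart}
Let $f: \overline\D \rightarrow X$ be continuous, and holomorphic on $\D$. There exist an open set $W \subset \C \times \C^n$ and a holomorphic map $\Phi: W \rightarrow X$ such that $(z,w) \mapsto (z, \Phi(z,w))$ maps $W$ biholomorphically onto a neighbourhood of the graph of $f$ in $\C \times X$.
\end{theorem}

The second is the smooth case of the Wiener--Masani factorisation \cite{WM57}. It is obtained by applying \cite[Thm.8.1.1]{PS86} to the loop $H^{1/2}$.

\begin{theorem} \label{theoremfactor}
Let $H$ be a smooth map from $\partial \D$ to the positive definite hermitian $n \times n$ matrices. There exists a smooth map $P: \overline\D \rightarrow GL_n(\C)$, holomorphic on $\D$, such that $P^* H P=I$ on $\partial \D$.
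\end{theorem}

The next proposition contains all that we need about deformations.

\begin{proposition} \label{propositiondeform}
Let $h$ be a K\"ahler form on $X$. Let $f$ be a disc that extends continuously to $\overline\D$ and satisfies
\begin{equation} \label{tail}
\int_{r<|z|<1} f^* h = O(1-r) \qquad \text{as } r \to 1.
\end{equation}
Let $L \subset T_{X,f(0)}$ be a hyperplane. Then there exist a basis $v_1, \ldots, v_n$ of $T_{X,f(0)}$ with $v_2, \ldots, v_n \in L$, real numbers $q_1, \ldots, q_n$ with
\begin{equation} \label{trace}
q_1+ \cdots + q_n = - \int_\D f^* \Ric(h),
\end{equation}
and for all $1 \leq j \leq n$ and $0 \leq k \leq 2$ a deformation $f_t$ of $f$, said to be of type $(j,k)$, with the following properties.
\begin{enumerate}
\item[\rm (a)] If $k=0$, the curve $t \mapsto f_t(0)$ has velocity $v_j$ at $t=0$. If $k \geq 1$, then $f_t(0)=f(0)$. Moreover $f_t'(0)=f'(0)+t v_j$ for $k=1$, and $f_t'(0)=f'(0)$ for $k=2$.
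\item[\rm (b)] The function $a(t):=A_h(f_t)$ is finite and smooth, and $\partial_t \partial_{\bar t}\, a(0)=k+q_j$.
\item[\rm (c)] Write $f'(0)=\sum \gamma_l v_l$. If $k=1$, then $\partial_t a(0)=\bar \gamma_j$.
\end{enumerate}
\end{proposition}

\begin{proof}
{\em Step 1: A chart along the disc.}
By Theorem \ref{theoremchart} we have $f(z)=\Phi(z,u(z))$, where $u: \overline\D \rightarrow \C^n$ is continuous, and holomorphic on $\D$. The linear maps
$$
J(z):=\partial_w \Phi(z,u(z)): \C^n \rightarrow T_{X,f(z)}
$$
are invertible and depend continuously on $z \in \overline\D$. Since $f'=\partial_z \Phi+J u'$, we have $|u'|=O(1+|f'|_h)$. So \eqref{tail} shows that the integral of $|u'|^2$ over $r<|z|<1$ is $O(1-r)$. The means $m_r(|u'|^2)$ are increasing, hence they are bounded, that is $u' \in \sH^2$.

Define a positive definite hermitian matrix $H(z)$ by $w^* H(z) w=|J(z) w|^2_h$. It is a smooth function of $(z,u(z))$, so its restriction to $\partial \D$ lies in $W^{1,2}$.

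\smallskip

{\em Step 2: A frame that is unitary on the boundary.}
We extend Theorem \ref{theoremfactor} to this matrix $H$ (see \cite{Tay05} for general results of this kind). Choose smooth positive definite $H_\nu$ converging to $H$ in $W^{1,2}(\partial \D)$, hence uniformly, and let $P_\nu$ be given by Theorem \ref{theoremfactor}. The identity $P_\nu^* H_\nu P_\nu=I$ bounds $P_\nu$ and $P_\nu^{-1}$ uniformly on $\partial \D$, and thus on $\overline\D$ by the maximum principle. Differentiating it along $z=e^{i\theta}$ gives
$$
Y_\nu+Y_\nu^* = -P_\nu^* (\partial_\theta H_\nu) P_\nu, \qquad \text{where } Y_\nu:=iz P_\nu^{-1} P_\nu'.
$$
The right hand side is bounded in $L^2(\partial \D)$. The matrix $Y_\nu$ has only positive Fourier modes and $Y_\nu^*$ has only negative ones, so they are orthogonal. Hence $Y_\nu$, and with it $P_\nu'$, is bounded in $\sH^2$. A subsequence of $(P_\nu)$ therefore converges uniformly on $\overline\D$ to an invertible matrix $P$ such that $P' \in \sH^2$ and $P^* H P=I$ on $\partial \D$.

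Let $p_1, \ldots, p_n$ be the columns of $P$. The sections $e_j:=J p_j$ form a holomorphic frame of $f^* T_X$, and we set $v_j:=e_j(0)$. After multiplying $P$ on the right by a constant unitary matrix we have $v_2, \ldots, v_n \in L$. Let $G:=P^* H P$ be the Gram matrix of the frame, and write $f'=\sum g_l e_l$. The functions $g_l$ are holomorphic and $g_l(0)=\gamma_l$. Both $g_l$ and $\partial_{\bar z} G$ are $O(1+|u'|+|P'|)$. Thus, as $r \to 1$,
\begin{equation} \label{boundary}
\sup_{|z|=r} |G-I| \rightarrow 0, \qquad m_r(|g_l|)=O(1), \qquad m_r(|\partial_{\bar z} G|)=O(1).
\end{equation}

\smallskip

{\em Step 3: Variation of the area.}
The graph of $u$ is compact in $W$, so for small $t$ we can define the deformation of type $(j,k)$ by
$$
f_t(z):=\Phi\big(z,\, u(z)+t z^k p_j(z)\big).
$$
Property (a) follows from the chain rule. The function $|f_t'|_h^2$ and each of its derivatives in $t, \bar t$ are dominated by a multiple of the integrable function $(1+|u'|+|P'|)^2$. So $a(t)$ is smooth and we can differentiate under the integral sign.

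Set $V:=\partial_t f_t|_{t=0}=z^k e_j$. The pull-back of the K\"ahler form $h$ by $(t,z) \mapsto f_t(z)$ is locally of the form $dd^c \psi$. We have $|f_t'|_h^2=\psi_{z \bar z}$, and at $t=0$ also $\langle V,f' \rangle_h=\psi_{t \bar z}$ and $|V|_h^2=\psi_{t \bar t}$. Hence at $t=0$
$$
\partial_t |f_t'|_h^2=\partial_z \langle V,f' \rangle_h, \qquad
\partial_t \partial_{\bar t} |f_t'|_h^2=\partial_z \partial_{\bar z} |V|_h^2.
$$
For $k=1$ the first identity, together with \eqref{stokes} and \eqref{boundary}, gives
$$
\partial_t a(0)=\lim_{r \to 1} r^2\, m_r\Big(\sum_l \bar g_l \langle e_j,e_l \rangle_h\Big)=\lim_{r \to 1} m_r(\bar g_j)=\bar\gamma_j.
$$
This is (c). Since $|V|_h^2=|z|^{2k} G_{jj}$, the second identity and \eqref{stokes} give
$$
\partial_t \partial_{\bar t}\, a(0)=\lim_{r \to 1} r^{2k}\, m_r\big(k\, G_{jj}+\bar z\, \partial_{\bar z} G_{jj}\big).
$$
The case $k=0$ shows that $q_j:=\lim_{r \to 1} m_r(\bar z\, \partial_{\bar z} G_{jj})$ exists and is real. As $G_{jj}$ tends to $1$ at the boundary, we obtain (b).

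Finally we have $\partial_{\bar z} \log \det G=\tr(G^{-1} \partial_{\bar z} G)$. So \eqref{boundary} and \eqref{stokes} yield
$$
\sum_j q_j=\lim_{r \to 1} m_r(\bar z\, \partial_{\bar z} \log \det G)=\lim_{r \to 1} \int_{|z|<r} dd^c \log \det G.
$$
The frame is holomorphic, so $dd^c \log \det G=-f^* \Ric(h)$. This form is integrable because $f$ has finite area, and \eqref{trace} follows.
\end{proof}

\section{The Schwarz lemma}

Rational curves enter through the following standard variant of Brody's lemma \cite{Bro78}. Its proof uses the removal of singularities \cite[Thm.4.1.2]{MS12}: a holomorphic map $\C \rightarrow X$ of finite area extends holomorphically to $\PP^1$.

\begin{lemma} \label{lemmabrody}
Let $h$ be a K\"ahler form on $X$, and let $b>0$ be such that $h \cdot C>b$ for every rational curve $C$. Let $\sK_b$ be the set of discs $f$ with $A_h(f) \leq b$. Then $\sK_b$ is compact for locally uniform convergence, $A_h$ is lower semicontinuous on it, and there is a constant $\kappa$ such that
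\begin{equation} \label{meanvalue}
|f'(0)|_h^2 \leq \kappa\, A_h(f) \qquad \text{for all } f \in \sK_b.
\end{equation}
\end{lemma}

\begin{proof}
Suppose that $f_\nu \in \sK_b$ and $|f_\nu'(0)|_h \to \infty$. Let $z_\nu$ maximise $(\frac12-|z|)|f_\nu'(z)|_h$ on $|z| \leq \frac12$, and let $R_\nu \to \infty$ be the maximum. The maps
$$
g_\nu(\zeta):=f_\nu\big(z_\nu+\zeta/|f_\nu'(z_\nu)|_h\big)
$$
satisfy $|g_\nu'(0)|_h=1$, and $|g_\nu'|_h \leq 2$ on $|\zeta|<R_\nu/2$. A subsequence converges to a non-constant map $\C \rightarrow X$, which has area at most $b$ by Fatou's lemma. It extends to $\PP^1$, and its image is a rational curve with $h \cdot C \leq b$, a contradiction.

So $|f'(0)|_h$ is bounded on $\sK_b$. Applying this to the discs $\zeta \mapsto f(z+(1-|z|)\zeta)$, we see that $(1-|z|)|f'(z)|_h$ is bounded uniformly for $f \in \sK_b$ and $z \in \D$. Ascoli's theorem and Fatou's lemma give the first two assertions. Moreover there is a $\rho>0$ such that every $f \in \sK_b$ maps $\{|z|<\rho\}$ into one of finitely many charts on which $h$ is comparable to the euclidean metric. The mean value inequality for $f'$ in this chart gives \eqref{meanvalue}.
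\end{proof}

\begin{proof}[Proof of Theorem \ref{theoremschwarz}]
{\em Step 1: Choice of the constants.}
For a disc $f$ we set $s(f):=|f'(0)|^2_\omega$. By Remark \ref{remarkfinite} there is a $\delta>0$ such that $\omega \cdot C>n+1+\delta$ for every rational curve $C$. By Lemma \ref{lemmabrody}, applied to $\omega$, there is an $S \geq \delta$ such that for every disc $f$
\begin{equation} \label{defS}
A_\omega(f) \leq n+1+\delta \qquad \Longrightarrow \qquad s(f) \leq S.
\end{equation}
Let $B \geq 0$ be an upper bound for the bisectional curvature of $\omega$. For a holomorphic vector field $\xi(t)$ along a holomorphic curve $x(t)$ we then have
\begin{equation} \label{defB}
\partial_t \partial_{\bar t} |\xi|_\omega^2=|\nabla_t \xi|_\omega^2-R_\omega(x', \overline{x'}, \xi, \bar\xi) \geq -B\, |x'|_\omega^2\, |\xi|_\omega^2.
\end{equation}
Set
$$
M:=(n-1)B+1, \qquad N:=M e^{MS} S/\delta.
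$$
These constants depend only on $(X, \omega)$. We now fix a K\"ahler form $h$ with $\Ric(h) \geq \omega-h$, and we will prove that $Nh \geq M \omega$. Consider the functional
$$
F(f):=e^{M s(f)}-N A_h(f).
$$

\smallskip

{\em Step 2: Extremal discs.}
Call a number $b \in (0, \delta]$ admissible if $h \cdot C>b$ for every rational curve $C$. For admissible $b$, Lemma \ref{lemmabrody} shows that $F$ attains its maximum on $\sK_b=\{A_h \leq b\}$. Let $f$ be a maximiser. Comparing $f$ with the disc $z \mapsto f(rz)$ we get
$$
N \int_{r<|z|<1} f^* h \leq e^{M s(f)}-e^{M r^2 s(f)}=O(1-r),
$$
which is \eqref{tail}. For $|z|>\frac12$ the points $z+(1-|z|)\zeta$ with $\zeta \in \D$ have modulus greater than $2|z|-1$. So the disc $\zeta \mapsto f(z+(1-|z|)\zeta)$ has area $O(1-|z|)$, and \eqref{meanvalue} gives
$$
|f'(z)|_h=O\big((1-|z|)^{-1/2}\big).
$$
This bound is integrable along radii, so $f$ extends continuously to $\overline\D$. Thus Proposition \ref{propositiondeform} applies to $f$. Whenever $f'(0) \neq 0$ we apply it with $L$ the $\omega$-orthogonal complement of $f'(0)$.

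\smallskip

{\em Step 3: A bound that does not depend on $h$.}
We claim that
\begin{equation} \label{apriori}
s(f) \leq S
\end{equation}
for every maximiser $f$ as in Step 2. We can assume $f'(0) \neq 0$. By (a) and the choice of $L$, the deformations of type $(1,2)$ and of type $(j,1)$ with $j \geq 2$ satisfy $s(f_t) \geq s(f)$. They cannot decrease the $h$-area, since otherwise $f_t \in \sK_b$ and $F(f_t)>F(f)$. By (b) this implies $2+q_1 \geq 0$, and $1+q_j \geq 0$ for $j \geq 2$. Using $\omega \leq \Ric(h)+h$ and \eqref{trace} we obtain
$$
A_\omega(f) \leq -\sum_j q_j+A_h(f) \leq n+1+\delta.
$$
Now \eqref{apriori} follows from \eqref{defS}. In particular $F \leq e^{MS}$ on $\sK_b$ for every admissible $b$.

It follows that $\delta$ itself is admissible. Otherwise Remark \ref{remarkfinite} provides a rational curve $C$ of minimal $h$-degree, and $h \cdot C \leq \delta$. Let $\sigma: \PP^1 \rightarrow C$ be its normalisation, with a coordinate such that $\sigma'(0) \neq 0$. For every $R>0$ the $h$-area of the disc $z \mapsto \sigma(Rz)$ is strictly less than $h \cdot C$, so it is an admissible number. Hence
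$$
\exp\big(M R^2 |\sigma'(0)|_\omega^2\big)-N\delta \leq e^{MS}
$$
for all $R$, which is absurd.

\smallskip

{\em Step 4: Moving the centre, conclusion.}
Suppose that $N|v|_h^2<M|v|_\omega^2$ for some tangent vector $v$. After rescaling $v$ there is a disc $g$ with $g'(0)=v$. For small $\varepsilon>0$ the disc $z \mapsto g(\varepsilon z)$ lies in $\sK_\delta$, and the value of $F$ on it is
$$
1+\varepsilon^2 \big(M|v|_\omega^2-N|v|_h^2\big)+o(\varepsilon^2)>1.
$$
Let $f$ be a maximiser of $F$ on $\sK_\delta$, and write $s:=s(f)$. Since $F(f)>1$ we have $s>0$. With \eqref{apriori} we also get $N A_h(f)<e^{Ms}-1 \leq M s\, e^{MS}$, so that
\begin{equation} \label{smallarea}
A_h(f)<\frac{\delta s}{S} \leq \min(\delta, s).
\end{equation}
In particular every deformation from Proposition \ref{propositiondeform} stays in $\sK_\delta$ for small $t$, and $F(f_t)$ has a local maximum at $t=0$. Setting $\lambda:=M e^{Ms}/N$, we obtain at $t=0$
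\begin{align}
\partial_t A_h(f_t) &= \lambda\, \partial_t s(f_t), \label{first} \\
k+q_j &\geq \lambda \big(\partial_t \partial_{\bar t}\, s(f_t)+M |\partial_t s(f_t)|^2\big). \label{second}
\end{align}

Take first $k=1$, so that $s(f_t)=|f'(0)+t v_j|_\omega^2$. By (c), equation \eqref{first} reads $\bar\gamma_j=\lambda \langle v_j, f'(0) \rangle_\omega$. For $j \geq 2$ the right hand side vanishes, hence $f'(0)=\gamma_1 v_1$ with $\gamma_1 \neq 0$. For $j=1$ we then get $\lambda |v_1|_\omega^2=1$ and $|\partial_t s(f_t)|^2=s\, |v_1|_\omega^2$. Thus \eqref{second} becomes
\begin{equation} \label{fixedcentre}
q_1 \geq Ms, \qquad \text{and} \qquad 1+q_j \geq \lambda |v_j|_\omega^2 \quad \text{for } j \geq 2.
\end{equation}

Take now $k=0$ and $j \geq 2$. We apply \eqref{defB} to $x(t)=f_t(0)$ and $\xi(t)=f_t'(0)$. By (a) and \eqref{second} this gives
$$
q_j \geq -Bs\, \lambda |v_j|_\omega^2.
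$$
If $q_j<0$, then $\lambda |v_j|_\omega^2<1$ by \eqref{fixedcentre}. So $q_j \geq -Bs$ in all cases.

We add these inequalities and use \eqref{trace} together with $\Ric(h) \geq -h$:
$$
s=Ms-(n-1)Bs \leq \sum_j q_j=-\int_\D f^* \Ric(h) \leq A_h(f).
$$
This contradicts \eqref{smallarea}. The theorem therefore holds with $c=M/N$.
\end{proof}

\section{Proof of the main theorem}

We use the Aubin--Yau theorem in the following form.

\begin{theorem} \cite{Aub78, Yau78} \label{theoremAY}
Let $\omega$ be a K\"ahler form on $X$ such that the class $K_X+\omega$ is K\"ahler. Then this class contains a K\"ahler form $h$ with $\Ric(h)=\omega-h$.
\end{theorem}

To obtain this from the usual statement, take a K\"ahler form $h_0$ in the class and write $\Ric(h_0)+h_0-\omega=dd^c \rho$. Then $h=h_0+dd^c \varphi$, where $\varphi$ solves $(h_0+dd^c \varphi)^n=e^{\varphi+\rho} h_0^n$.

\begin{proposition} \label{propositionadjoint}
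Let $\omega$ be a K\"ahler form on $X$ such that $\omega \cdot C>n+1$ for every rational curve $C \subset X$. Then the class $K_X+\omega$ is K\"ahler.
\end{proposition}

\begin{proof}
Let $c$ be the constant of Theorem \ref{theoremschwarz}. Suppose that $t \geq 1$ and that $K_X+t\omega$ is K\"ahler. By Theorem \ref{theoremAY} this class contains a K\"ahler form $h$ with
$$
\Ric(h)=t\omega-h \geq \omega-h.
$$
So $h \geq c\,\omega$, and $h-\frac{c}{2}\omega$ is a K\"ahler form in the class $K_X+(t-\frac{c}{2})\omega$. For a large integer $l$ the class $K_X+(1+\frac{lc}{2})\omega$ is K\"ahler, and $l$ such steps lead to $K_X+\omega$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{theoremmain} and \ref{theoremCH}]
Since $K_X$ is not nef, every K\"ahler class has a positive multiple $\omega$ such that $\alpha:=K_X+\omega$ is nef but not K\"ahler. Fix any such $\omega$. For every integer $m \geq 1$ the class $\omega+m\alpha$ is K\"ahler, whereas
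$$
K_X+(\omega+m\alpha)=(m+1)\alpha
$$
is not. By Proposition \ref{propositionadjoint} there is a rational curve $C_m$ such that
$$
\omega \cdot C_m+m\, \alpha \cdot C_m \leq n+1.
$$
Both terms are non-negative, so $\omega \cdot C_m \leq n+1$ and $\alpha \cdot C_m \to 0$. By Remark \ref{remarkfinite} the numbers $\alpha \cdot C_m$ take only finitely many values. Hence for large $m$ the curve $C:=C_m$ satisfies $\alpha \cdot C=0$, and
$$
0<-K_X \cdot C=\omega \cdot C \leq n+1.
$$
This proves Theorem \ref{theoremmain}, which contains Theorem \ref{theoremCH}.
\end{proof}

\end{document}
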